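\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\IIi}{${\textrm{II}}_1$ }
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ce}[2]{\mathbb E_{#1}\left(#2\right)}
\newcommand{\nm}[1]{\left\|{#1}\right\|}
\newcommand{\VN}[1]{\mathcal L(#1)}
\newcommand{\vnotimes}{\mathbin{\overline{\otimes}}}
\newcommand{\Norm}[1]{\mathcal N(#1)}
\newcommand{\Normo}[2]{\mathcal N^{#2}(#1)}
\newcommand{\Unit}[1]{\mathcal U(#1)}
\newcommand{\HS}{\mathcal H}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\Sym}{\mathrm{Sym}}
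\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dual}{\widehat\Lambda}

\title{Semi-regular masas of maximal complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Since the work of Dixmier and Tauer, masas in the hyperfinite \IIi factor have been distinguished by a succession of invariants. In this paper we determine the exact complexity of their classification. Conjugacy of masas in the hyperfinite \IIi factor is a complete orbit equivalence relation, so it is as hard as the isomorphism problem for all separable C$^*$-algebras. This is already true for semi-regular masas with any prescribed countable length and any prescribed amenable groups in the normalising tower. The method also shows that isomorphism of separable \IIi factors is complete, and that every Polish group is a quotient of a closed subgroup of the unitary group of $\ell^2$.
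\end{abstract}

\section{Introduction}\label{Intro}
Dixmier \cite{Dixmier.Masa} sorted the maximal abelian self-adjoint subalgebras (masas) $A$ of a \IIi factor $M$ by means of the group $\Norm{A}$ of unitaries normalising $A$. The masa is Cartan if this group generates $M$, and semi-regular if it generates a proper subfactor. In the hyperfinite \IIi factor $R$ any two Cartan masas are conjugate by an automorphism \cite{CFW}. Tauer \cite{Tauer.Masa} found infinitely many non-conjugate semi-regular masas by taking normalisers repeatedly, and White and Wiggins \cite{WW} continued her process transfinitely. Put $\Normo{A}{0}=A$ and $\Normo{A}{\beta+1}=\Norm{\Normo{A}{\beta}}''$, and at limit ordinals take the algebra generated by the earlier terms. The length of $A$ is the first ordinal at which this tower becomes constant. Extending a result of Jones and Popa \cite{Jones.PropertiesMasas}, White and Wiggins showed that for every countable ordinal $\alpha>1$ and all non-trivial countable amenable groups $(G_\beta)_{1\leq\beta<\alpha}$, there is a semi-regular masa $A$ in $R$ of length $\alpha$ with $\Normo{A}{\alpha}=R$ and
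\begin{equation}\label{Intro.Groups}
\Norm{\Normo{A}{\beta}}/\Unit{\Normo{A}{\beta}}\cong G_\beta,\qquad 1\leq\beta<\alpha.
\end{equation}

Each of these results produces an invariant and shows that it takes many values. Behind them lies the question of how much information is needed to determine a masa up to conjugacy. The following notions make this question precise.
\begin{dfn}
Let $E$ and $F$ be equivalence relations on standard Borel spaces. Then $E$ is \emph{Borel reducible} to $F$ if there is a Borel map $f$ such that $x\mathrel{E}y$ if and only if $f(x)\mathrel{F}f(y)$. An \emph{orbit equivalence relation} is one induced by a Borel action of a Polish group. We call $F$ \emph{complete} if it is Borel reducible to some orbit equivalence relation, and every orbit equivalence relation is Borel reducible to $F$.
\end{dfn}
Let $\mathcal X$ be the standard Borel space of pseudometrics on $\N$. We regard a point of $\mathcal X$ as a Polish metric space with a given dense sequence. Isometry on $\mathcal X$ is complete by a theorem of Gao and Kechris \cite{GK} and Clemens \cite{Clemens}. So is isomorphism of separable C$^*$-algebras, by a theorem of Sabok \cite{Sabok}.

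Less has been known for von Neumann algebras, which we always equip with the Effros Borel structure \cite{Effros}. Sasyk and T\"ornquist \cite{ST} proved that isomorphism of separable \IIi factors is not Borel and is not classifiable by countable structures. They also reduced it to an action of the unitary group $\Unit{\ell^2}$. Spaas \cite{Spaas} obtained non-classification results for the Cartan masas of certain non-amenable factors. These results do not give completeness, and there is an obstacle to doing so. Completeness of any of these problems forces $\Unit{\ell^2}$ to have an action whose orbit equivalence relation is complete, and the existence of such an action is itself a long-standing question \cite{GK,GP}.

The masas of $R$ form a standard Borel space on which the Polish group $\Aut(R)$ acts, so their conjugacy is an orbit equivalence relation. Our main result is that it is as complicated as such a relation can be, and that fixing the invariants above does not make it any simpler.
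\begin{thm}\label{Intro.Main}
Let $\alpha\geq1$ be a countable ordinal and let $(G_\beta)_{1\leq\beta<\alpha}$ be non-trivial countable amenable groups. There is a Borel map $X\mapsto A_X$ from $\mathcal X$ to the masas of $R$ such that
\begin{enumerate}
\item each $A_X$ is semi-regular, has length $\alpha$ and satisfies (\ref{Intro.Groups});
\item $A_X$ and $A_{X'}$ are conjugate by an automorphism of $R$ if and only if $X$ and $X'$ are isometric.
\end{enumerate}
In particular, conjugacy of masas in $R$ is complete.
\end{thm}
Unlike those of \cite{WW}, the towers of these masas stop at a proper subfactor of $R$. We do not know whether the theorem holds for towers which reach $R$. The proof shows that the terminal subfactor already determines $X$, so conjugacy of irreducible subfactors of $R$ is complete as well.

The same construction gives two further results. The second answers a question of Kechris, for which see \cite{GP}, where Gao and Pestov settle the abelian case.
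\begin{thm}\label{Intro.Factors}
Isomorphism of \IIi factors with separable predual is complete.
\end{thm}
\begin{thm}\label{Intro.Polish}
Every Polish group is a topological quotient of a closed subgroup of $\Unit{\ell^2}$.
\end{thm}

The difficulty is that a metric space has no preferred countable dense set and no preferred measure class, whereas von Neumann algebraic constructions tend to remember any that they are given. In section \ref{Code} we code a metric space by a countable structure together with an ideal of summable sets, in such a way that the dense set is forgotten. This is the main new step. It combines an approximate back-and-forth argument of the kind familiar from metric Fra\"iss\'e theory \cite{BY} with an amalgamation modelled on the gluing of cube complexes along convex subcomplexes. In section \ref{Measure} we turn the code into a measure class on a compact abelian group. Section \ref{Masa} builds a masa from the associated Gaussian action; the use of spectral data of abelian group actions to study masas goes back to Packer \cite{Packer} and Neshveyev and St\o rmer \cite{NS}. In section \ref{Recover} we recover the measure class from the normalising tower and assemble the proof of Theorem \ref{Intro.Main}. Theorems \ref{Intro.Factors} and \ref{Intro.Polish} are proved in section \ref{Other}.

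\section{Coding a metric space}\label{Code}
In this section $(X,d)$ is a Polish metric space and $X_0$ is a countable dense subset. We write $\sd$ for symmetric difference. If $w$ is a positive function on a set $W$ and $y\subset W$, then $w(y)$ means $\sum_{h\in y}w(h)$.

\begin{dfn}
A \emph{shape} consists of a finite set $W$ of \emph{switches}, a finite set $J$ of \emph{links}, weights $w:W\rightarrow\Q_{>0}$ and $r:J\rightarrow\Q_{>0}$, a non-empty family $Y$ of subsets of $W$ called \emph{states}, and a set $L_j\subset Y\times Y$ for each $j\in J$. A \emph{diagram} is a shape together with a labelling $\pi:Y\rightarrow X$ such that
\begin{align}
d(\pi(y),\pi(z))&<w(y\sd z)&&\text{for distinct }y,z\in Y,\label{Code.D1}\\
d(\pi(y),\pi(z))&<r(j)&&\text{for }j\in J,\ (y,z)\in L_j.\label{Code.D2}
\end{align}
\end{dfn}
An \emph{embedding} $e$ of a shape $S$ into a shape $S'$ consists of weight-preserving injections $W\rightarrow W'$ and $J\rightarrow J'$, both denoted by $e$, and a set $c\subset W'$ called the \emph{offset}. These are required to satisfy the following two conditions.
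\begin{enumerate}[(a)]
\item The map $e_*:y\mapsto e(y)\sd c$ sends $Y$ into $Y'$, and sends $L_j$ into $L'_{e(j)}$ for each $j\in J$.
\item The map $y'\mapsto e^{-1}(y'\sd c)$ sends $Y'$ into $Y$, and sends $L'_{e(j)}$ into $L_j$ for each $j\in J$.
\end{enumerate}
For an embedding of diagrams we also require $\pi'\circ e_*=\pi$. Embeddings compose, with $(f\circ e)_*=f_*\circ e_*$. An embedding is an isomorphism if its injections are bijective. It is an \emph{inclusion} if its injections are inclusions and its offset is empty, in which case the map in (b) is intersection with $W$. Every embedding is an inclusion followed by an isomorphism, as one sees by translating $S'$ by the offset and renaming its switches and links.

\begin{lem}\label{Code.Chain}
There is a chain of inclusions $F_0\subset F_1\subset\dots$ of diagrams labelled in $X_0$, where $F_0$ has no switches or links, with the following extension property. Given embeddings $e:F\rightarrow F_n$ and $f:F\rightarrow F'$ of diagrams labelled in $X_0$, there are $m\geq n$ and an embedding $g:F'\rightarrow F_m$ with $g\circ f=e$. The chain can be chosen to be a Borel function of $X\in\mathcal X$.
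\begin{proof}
We first show that two embeddings $F\rightarrow F^1$ and $F\rightarrow F^2$ can be amalgamated. We may assume that both are inclusions and that $W^1\cap W^2=W$ and $J^1\cap J^2=J$. Then $Y^1\cap Y^2=Y$ by (b). Form a diagram with switches $W^1\cup W^2$, links $J^1\cup J^2$, states $Y^1\cup Y^2$ and sets $L_j^1\cup L_j^2$, where $L^i_j=\emptyset$ for $j\notin J^i$, keeping the given weights and labels. Condition (\ref{Code.D2}) is clear. For distinct $y\in Y^1$ and $z\in Y^2$ we have
$$
w(y\sd z)=w\big(y\sd(y\cap W)\big)+w\big((y\cap W)\sd(z\cap W)\big)+w\big((z\cap W)\sd z\big).
$$
The three pairs on the right lie in $Y^1$, $Y$ and $Y^2$ respectively, so (\ref{Code.D1}) follows from the triangle inequality. If $z\in Y^2$, then $z\cap W^1=z\cap W\in Y^1$, and the same argument applies to pairs in $L^2_j$ for $j\in J$. Hence $F^1$ is included in the new diagram, and by symmetry so is $F^2$.

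Let $F_0$ have the single state $\emptyset$, labelled by the first point of $X_0$. For each $n$ there are, up to renaming, only countably many pairs $(e,f)$ as in the statement. Treat all of them in a diagonal order, at each step amalgamating the current diagram with $F'$ over $F$. For $X\in\mathcal X$, take the labels to be indices in $\N$, fix in advance an enumeration of all candidate pairs, skip those which violate (\ref{Code.D1}) or (\ref{Code.D2}), and name new switches and links by the least unused integers. Each step then depends on only finitely many inequalities between rationals and values of $d$, so the construction is Borel.
\end{proof}
\end{lem}

Fix such a chain, and write $W_n$, $J_n$, $Y_n$, $L_j^n$ for the constituents of $F_n$. From now on put $W=\bigcup_nW_n$, $J=\bigcup_nJ_n$ and $Y=\bigcup_nY_n$. The extension property has two immediate consequences. Adjoining to $F_0$ a switch $h$ of large weight and a state $\{h\}$ with an arbitrary label shows that $\pi(Y)=X_0$. Adjoining a link to $F_n$ shows that, whenever $y,z\in Y$ and $q>d(\pi(y),\pi(z))$ is rational, there are $j$ and $m$ with $r(j)=q$ and $(y,z)\in L^m_j$. In the same way $W$ and $J$ are infinite.

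For $j\in J$, let $\overline L_j$ be the set of pairs $(y,z)$ of subsets of $W$ such that
$$
(y\cap W_n,z\cap W_n)\in L^n_j\quad\text{whenever }j\in J_n.
$$
By (b) it is enough to check this for infinitely many $n$. The set $\overline L_j$ contains each $L^n_j$ and is closed in the product topology. Let
$$
I=\{y\subset W:w(y)<\infty\},
$$
which is a Polish metric space with distance $w(y\sd z)$. Let $Z$ be the closure of $Y$ in $I$. By (\ref{Code.D1}), $\pi$ extends to a $1$-Lipschitz map $\pi:Z\rightarrow X$ with dense range.

\begin{dfn}
The \emph{code} of the chain is the tuple $(W,w,J,r,(\overline L_j)_{j\in J})$. An \emph{isomorphism} between two codes consists of weight-preserving bijections $s:W\rightarrow W'$ and $s:J\rightarrow J'$ and a set $c\in I'$, such that the map $\varphi(y)=s(y)\sd c$ carries $\overline L_j$ onto $\overline L'_{s(j)}$ for every $j$.
\end{dfn}
The labels are not part of the code, and the requirement $c\in I'$ says that $\varphi$ maps $I$ isometrically onto $I'$. We shall show that the code determines $X$ (Lemma \ref{Code.Metric}) and that $X$ determines the code (Lemma \ref{Code.Unique}).

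\begin{lem}\label{Code.Metric}
The set $Z$ is the closure in $I$ of the set of coordinates of pairs in $\bigcup_j\overline L_j\cap(I\times I)$, and for $y,z\in Z$ we have
\begin{equation}\label{Code.Formula}
d(\pi(y),\pi(z))=\inf\big\{w(y\sd y_1)+r(j)+w(z_1\sd z):j\in J,\ (y_1,z_1)\in\overline L_j\big\}.
\end{equation}
Consequently, spaces with isomorphic codes are isometric.
\begin{proof}
If $(y_1,z_1)\in\overline L_j\cap(I\times I)$, then the pairs $(y_1\cap W_n,z_1\cap W_n)\in L^n_j$ converge to $(y_1,z_1)$ in $I\times I$. Thus $y_1,z_1\in Z$ and $d(\pi(y_1),\pi(z_1))\leq r(j)$. Only such pairs contribute finite terms to (\ref{Code.Formula}), so the left hand side is at most the right.

On the other hand, every pair of states $(y_1,z_1)$ lies in some $\overline L_j$ with $r(j)$ as close as we please to $d(\pi(y_1),\pi(z_1))$. Since the states are dense in $Z$, this gives both the reverse inequality and the description of $Z$. Finally, $X$ is the separated completion of $Z$ for the pseudometric (\ref{Code.Formula}), and an isomorphism of codes preserves both $Z$ and this pseudometric.
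\end{proof}
\end{lem}

\begin{lem}\label{Code.Unique}
Let $(F_n)$ and $(F'_n)$ be chains as in Lemma \ref{Code.Chain}, formed from countable dense subsets $X_0$ and $X_0'$ of the same space $X$. There is an isomorphism $\varphi$ between their codes such that $\pi'\circ\varphi=\pi$ on $Z$.
\begin{proof}
For rational $\varepsilon>0$, define an \emph{$\varepsilon$-match} to be a shape $S$ with embeddings of shapes $e:S\rightarrow F_n$ and $e':S\rightarrow F'_{n'}$ such that $d(\pi e_*(y),\pi'e'_*(y))<\varepsilon$ for every state $y$ of $S$. The common shape of $F_0$ and $F_0'$ gives an $\varepsilon_0$-match for some $\varepsilon_0$. The proof has three parts.
\begin{enumerate}
\item \emph{Improving a match.} Let $(S,e,e')$ be an $\varepsilon$-match, let $m\geq n$ and let $\delta>0$ be rational. We claim that there is a $\delta$-match $(S_1,e_1,e'_1)$, with $S$ included in $S_1$, such that
\begin{itemize}
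\item $e_1$ and $e'_1$ extend $e$ and $e'$ on switches and links;
\item $e_1$ is an isomorphism onto the shape of $F_m$, with the same offset as $e$;
\item the offsets of $e'_1$ and $e'$ differ by a single switch, which has weight $\varepsilon$ and is not in the range of $e'$.
\end{itemize}
Factor $e:S\rightarrow F_m$ as an inclusion $S\subset S_1$ followed by an isomorphism $e_1$. The inequalities (\ref{Code.D1}) and (\ref{Code.D2}) are strict and finite in number. We can therefore perturb $\pi(e_1)_*$ by less than $\delta$ to a labelling $\rho$ of $S_1$ with values in $X'_0$, in such a way that $(S_1,\rho)$ is a diagram and $d(\rho(y),\pi'e'_*(y))<\varepsilon$ for all states $y$ of $S$.

Now form a cylinder $C$ over $S$ by adjoining one switch $h$ of weight $\varepsilon$. The states of $C$ are the sets $y$ and $y\cup\{h\}$, where $y$ is a state of $S$. For each pair $(y,z)$ attached to a link of $S$, attach to that link in $C$ the two pairs $(y,z)$ and $(y\cup\{h\},z\cup\{h\})$. Label $y$ by $\pi'e'_*(y)$ and $y\cup\{h\}$ by $\rho(y)$. This is a diagram, since
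$$
d(\pi'e'_*(y),\rho(z))\leq d(\pi'e'_*(y),\pi'e'_*(z))+d(\pi'e'_*(z),\rho(z))<w(y\sd z)+\varepsilon.
$$
The diagram $(S,\pi'e'_*)$ is included in $C$, while $(S,\rho)$ embeds in $C$ with offset $\{h\}$. By the extension property, $e'$ extends to an embedding of $C$ into some term of $(F'_n)$. Composing, we obtain an embedding of $(S,\rho)$ into that term. It agrees with $e'$ on switches and links, and its offset differs from that of $e'$ by the image of $h$. A second use of the extension property extends it to an embedding $e'_1$ of $(S_1,\rho)$, and the claim follows.

\item \emph{Passing to the limit.} Apply the claim repeatedly, exchanging the roles of the two chains each time and letting $m$ tend to infinity. This gives $\varepsilon_k$-matches $(S_k,e_k,e'_k)$ with $S_0\subset S_1\subset\dots$ and $\varepsilon_k=2^{-k}$ for $k\geq1$. The injections $e_k$ combine to give bijections $e$ from the switches and links of $\bigcup_kS_k$ onto $W$ and $J$. If $c_k$ is the offset of $e_k$, then $w(c_k\sd c_{k+1})\leq\varepsilon_k$, so $c_k$ converges in $I$ to some $c$. Define $e'$, $c_k'$ and $c'\in I'$ similarly.

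For odd $k$, the map $e_k$ is an isomorphism onto the shape of some $F_{n_k}$, and $n_k\rightarrow\infty$. Later changes of offset avoid $W_{n_k}$, so $c\cap W_{n_k}=c_k$. Hence, for every set $y$ of switches of $\bigcup_kS_k$,
$$
(e(y)\sd c)\cap W_{n_k}=(e_k)_*(y_k),
$$
where $y_k$ is the set of those members of $y$ which are switches of $S_k$. It follows that $(e(y)\sd c,e(z)\sd c)$ lies in $\overline L_{e(j)}$ if and only if $(y_k,z_k)$ is attached to the link $j$ in $S_k$ for all large $k$. Using even $k$, the same condition characterises $(e'(y)\sd c',e'(z)\sd c')\in\overline L'_{e'(j)}$. Therefore
$$
\varphi:e(y)\sd c\longmapsto e'(y)\sd c'
$$
is an isomorphism of codes.

\item \emph{The labels.} Let $y$ be a state of some $S_k$. As $l\rightarrow\infty$, the states $(e_l)_*(y)$ and $(e'_l)_*(y)$ converge to $e(y)\sd c$ and $e'(y)\sd c'$, and their labels are within $\varepsilon_l$ of each other. Thus $\pi'\circ\varphi$ and $\pi$ agree at $e(y)\sd c$. For odd $k$, every state of $F_{n_k}$ is within $w(c_k\sd c)$ of such a point, so these points are dense in $Z$.\qedhere
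\end{enumerate}
\end{proof}
\end{lem}

An isometry $X\rightarrow X'$ can be used to transport the labels of a chain without changing its code. The two lemmas therefore show that $X$ and $X'$ are isometric if and only if their codes are isomorphic.

\section{A measure class on a compact group}\label{Measure}
In this section we replace the code by a measure class. For all $X\in\mathcal X$ we may take $W$ and $J$ to be two fixed copies of $\N$. Put
$$
P=J\sqcup\big(W\times\{0,1\}\times\{1,2\}\big),\qquad K=(\Z/2\Z)^P,
$$
and identify points of the compact group $K$ with subsets of $P$. For $y,E\subset W$ and $i\in\{1,2\}$, write $y^i_E=\{(h,1_y(h),i):h\in E\}$. Consider the following countably many families of finite subsets of $P$:
\begin{enumerate}[(i)]
\item all singletons;
\item the singletons in $W\times\{0,1\}\times\{1\}$;
\item the sets $\{h\}\times\{b\}\times\{1,2\}$, for $h\in W$ and $b\in\{0,1\}$;
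\item for each $q\in\Q_{>0}$, the sets $\{h\}\times\{0,1\}\times\{1,2\}$ with $w(h)=q$;
\item for each $q\in\Q_{>0}$, the singletons $\{j\}$ with $j\in J$ and $r(j)=q$;
\item the sets $\{j\}\cup y^1_E\cup z^2_E$, where $j\in J$, $(y,z)\in\overline L_j$ and $E\subset W$ is finite.
\end{enumerate}
List these families in an order which does not depend on $X$. Fix a probability measure giving positive mass to each finite subset of $P$, and for $i\geq1$ let $\sigma_i$ be its restriction to the $i$-th family. Let $\sigma_0$ be the distribution of $y^1_W$, where $y\subset W$ is the random set for which the events $h\in y$ are independent with probabilities
$$
\tfrac12(1-t_h),\qquad t_h=\tfrac12\min(w(h),1)^{1/2}.
$$
All these measures are Borel functions of $X$. For (vi), note that it suffices to use pairs $(y,z)$ from the finite sets $L^n_j$. We use primes for the objects associated to a second space $X'$.

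\begin{lem}\label{Measure.K}
If $X$ and $X'$ are isometric, then some permutation of $P$ carries the measure class of $\sigma_i$ to that of $\sigma'_i$ for every $i\geq0$. Conversely, if some continuous automorphism of $K$ does this, then $X$ and $X'$ are isometric.
\begin{proof}
Let $s$ be a pair of weight-preserving bijections $(W,w)\rightarrow(W,w')$ and $(J,r)\rightarrow(J,r')$, and let $c\subset W$ be arbitrary. These define a permutation of $P$ by
\begin{equation}\label{Measure.Perm}
j\mapsto s(j),\qquad(h,b,i)\mapsto\big(s(h),b+1_c(s(h)),i\big),
\end{equation}
with addition modulo $2$. The permutations of this form are exactly those which match the families (ii)--(v) for $X$ with those for $X'$. The permutation (\ref{Measure.Perm}) sends $y^i_E$ to $(s(y)\sd c)^i_{s(E)}$. Since the sets $\overline L_j$ are closed in the product topology, it matches the families (vi) if and only if $y\mapsto s(y)\sd c$ carries each $\overline L_j$ onto $\overline L'_{s(j)}$.

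By Kakutani's theorem \cite{Kakutani}, two product measures on $\{0,1\}^W$ whose marginal probabilities lie in $[1/4,3/4]$ are equivalent if and only if the differences of these probabilities are square summable. Hence (\ref{Measure.Perm}) carries the class of $\sigma_0$ to that of $\sigma'_0$ if and only if $\sum_{h\in c}\min(w'(h),1)<\infty$, that is, if and only if $c\in I'$.

Thus the permutations of $P$ which match all the measure classes are precisely those induced by isomorphisms of codes. A continuous automorphism of $K$ which preserves family (i) is induced by a permutation of $P$, because the singletons generate a dense subgroup. The result now follows from section \ref{Code}.
\end{proof}
\end{lem}

We next combine the $\sigma_i$ into one measure in a way that survives taking convolution powers. Put
$$
\Lambda=\Big(\bigoplus_P\Z/2\Z\Big)\oplus\Z,\qquad\dual=K\times\T,
$$
where $\T=\mathbb R/\Z$. Permutations of $P$ act on both groups. There is a Cantor set in $\T$ whose points are linearly independent over $\Z$ \cite[Chapter 5]{Rudin}. Choose pairwise disjoint Cantor sets $(C_i)_{i\geq0}$ inside it, and symmetric non-atomic probability measures $m_i$ on $C_i\cup-C_i$. Let
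$$
T_i=\{t\in\T:2t\in2C_i\cup-2C_i\}.
$$
By independence, the sets $T_i$ are pairwise disjoint and do not contain $0$. They are Lebesgue null, since the translates of $T_i$ by the points of $C_{i+1}$ are pairwise disjoint. They are also null for every convolution $m_{i_1}*\dots*m_{i_n}$ with $n\geq2$. Indeed, such a measure is carried by sums $\pm t_1\pm\dots\pm t_n$ of distinct points of the Cantor set, and by independence these sums do not lie in $T_i$.

Define finite measures on $\dual$ by
$$
\sigma_X=\mathrm{Haar}+\sum_{i\geq0}2^{-i}\,\sigma_i\times m_i,\qquad\kappa_X=\delta_0+\sum_{n\geq1}\frac{\sigma_X^{*n}}{n!}.
$$
The measure $\sigma_X$ is symmetric and non-atomic, and is a Borel function of $X$.

\begin{prop}\label{Measure.Main}
If $X$ and $X'$ are isometric, then some permutation of $P$ carries the class of $\sigma_X$ to that of $\sigma_{X'}$. If some continuous automorphism $\phi$ of $\dual$ carries the class of $\kappa_X$ to that of $\kappa_{X'}$, then $X$ and $X'$ are isometric.
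\begin{proof}
The first statement follows from Lemma \ref{Measure.K}. For the second, the properties of the sets $T_i$ show that the restriction of $\kappa_X$ to $K\times T_i$ is $2^{-i}\sigma_i\times m_i$. The automorphism $\phi$ acts as $\pm1$ on the identity component $\T$, and induces an automorphism $\phi_K$ of $K=\dual/\T$. Since
$$
2\phi(k,t)=\phi(0,2t)=(0,\pm2t),
$$
it preserves each set $K\times T_i$. It therefore carries the class of $\sigma_i\times m_i$ to that of $\sigma'_i\times m_i$. Projecting to $K$, we see that $\phi_K$ carries the class of $\sigma_i$ to that of $\sigma'_i$ for every $i$, and Lemma \ref{Measure.K} applies.
\end{proof}
\end{prop}

\section{A masa from a Gaussian action}\label{Masa}
In this section we construct the masas of Theorem \ref{Intro.Main} and compute their normalising towers. Fix $\alpha$ and $(G_\beta)$ as in that theorem. If $\alpha>1$, let $B\subset R$ be a semi-regular masa of length $\alpha$ which has $\Normo{B}{\alpha}=R$ and satisfies (\ref{Intro.Groups}), as provided by \cite[Theorem 2]{WW}. If $\alpha=1$, let $B$ be a Cartan masa in $R$.

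We begin with the part of the construction which does not depend on $X$. Let $\dual_0=(\bigoplus_P\Z/2\Z)\times\Q/\Z$, a countable dense subgroup of $\dual$ which is invariant under permutations of $P$. Regarding its elements as characters of $\Lambda$, define
$$
R_0=\overline{\bigotimes_{(\chi,k)\in\dual_0\times\N}}M_2(\mathbb C),\qquad\theta_\lambda=\bigotimes_{(\chi,k)}\mathrm{Ad}\begin{pmatrix}1&0\\0&\chi(\lambda)\end{pmatrix},\quad\lambda\in\Lambda,
$$
where the tensor product is taken with respect to the trace. If $\lambda\neq0$, then the same non-trivial automorphism occurs in infinitely many tensor factors, so $\theta_\lambda$ is outer. The diagonal masa $D\subset R_0$ is fixed pointwise. Let $\Lambda$ act trivially on $R$ and put
$$
N_0=R_0\vnotimes R,\qquad N=N_0\rtimes\Lambda=(R_0\rtimes\Lambda)\vnotimes R.
$$
As the action on $N_0$ is outer, $N_0'\cap N=\mathbb C1$. We write $(u_\lambda)$ for the implementing unitaries.

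Given $X\in\mathcal X$, consider the cyclic orthogonal representation of $\Lambda$ with spectral measure $\sigma_X$, and the associated Gaussian action on a probability space $\Omega$. We need the following standard facts, for which see \cite[Appendices C--E]{Kechris.Global}. Up to conjugacy, the action depends only on the class of $\sigma_X$. Its Koopman representation $U$ on $L^2(\Omega)$ is the symmetric Fock representation, and so has maximal spectral type $\kappa_X$. Since $\sigma_X$ is non-atomic, the action is weakly mixing. Define
$$
M_X=\big(N_0\vnotimes L^\infty(\Omega)\big)\rtimes\Lambda,\qquad A_X=(D\vnotimes B)\vee\VN{\Lambda},
$$
using the diagonal action. Thus $A_X\subset N\subset M_X$, and $N\neq M_X$.

\begin{thm}\label{Masa.MainThm}
With the notation above, $M_X$ is a hyperfinite \IIi factor and $A_X$ is a semi-regular masa in $M_X$. This masa has length $\alpha$, satisfies (\ref{Intro.Groups}), and has $\Normo{A_X}{\alpha}=N$.
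\begin{proof}
Each $u_\lambda$ commutes with $D\vnotimes B$, which is a masa in $N_0$. Comparing Fourier coefficients gives
$$
(D\vnotimes B)'\cap M_X=(D\vnotimes B)\vnotimes\big(L^\infty(\Omega)\rtimes\Lambda\big).
$$
As $\Lambda$ is abelian and acts ergodically on $\Omega$, the algebra $\VN{\Lambda}$ is a masa in $L^\infty(\Omega)\rtimes\Lambda$. Hence $A_X$ is a masa in $M_X$. It lies in the factor $N$, so $N'\cap M_X=\mathbb C1$. In particular $M_X$ is a \IIi factor. It is injective with separable predual, and so is hyperfinite \cite{Connes}.

Next we show that if $\VN{\Lambda}\subset Q\subset N$, then every unitary $v\in M_X$ normalising $Q$ lies in $N$. By weak mixing, there is a sequence $(\lambda_n)$ such that $\tr(fu_{\lambda_n}f'u_{\lambda_n}^*)\rightarrow0$ for all $f,f'\in L^\infty(\Omega)$ of mean zero. For $x,x'\in N$ we have
$$
\ce{N}{xfu_{\lambda_n}f'x'}=\tr(fu_{\lambda_n}f'u_{\lambda_n}^*)\,xu_{\lambda_n}x'.
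$$
The elements $xf$ span a $\nm{\cdot}_2$-dense subspace of the kernel of $\mathbb E_N$. It follows that $\nm{\ce{N}{v_0u_{\lambda_n}v_0^*}}_2\rightarrow0$ whenever $\ce{N}{v_0}=0$. Write $v=v_1+v_0$ with $v_1=\ce{N}{v}$. Since $vu_{\lambda_n}v^*\in N$,
$$
1=\nm{v_1u_{\lambda_n}v_1^*+\ce{N}{v_0u_{\lambda_n}v_0^*}}_2\leq\nm{v_1}_2+o(1).
$$
Therefore $v=v_1\in N$. By transfinite induction, the normalising tower of $A_X$ in $M_X$ is the same as its normalising tower in $N$.

It remains to compute the latter. We have $A_X=A_0\vnotimes B$, where $A_0=D\vee\VN{\Lambda}$ is a masa in $R_0\rtimes\Lambda$. Let $v$ be the flip $e_{12}+e_{21}$ in one of the tensor factors of $R_0$. It normalises $D$, and $vu_\lambda v^*=v\theta_\lambda(v^*)u_\lambda\in Du_\lambda$. These flips generate $R_0$ together with $D$, so $A_0$ is Cartan in $R_0\rtimes\Lambda$.

We now use two results on tensor products of \IIi factors. For masas, $\Norm{A_1\vnotimes A_2}''=\Norm{A_1}''\vnotimes\Norm{A_2}''$ \cite{Chifan}. For irreducible subfactors $Q_1$ and $Q_2$, every normaliser of $Q_1\vnotimes Q_2$ is a unitary of $Q_1\vnotimes Q_2$ multiplied by $v_1\otimes v_2$ for some $v_i\in\Norm{Q_i}$ \cite{SWW}. For $\beta\geq1$ the algebra $\Normo{B}{\beta}$ is an irreducible subfactor of $R$, since it contains the factor $\Normo{B}{1}$, which contains the masa $B$. By induction,
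$$
\Normo{A_X}{\beta}=(R_0\rtimes\Lambda)\vnotimes\Normo{B}{\beta},\qquad\beta\geq1,
$$
and the groups in (\ref{Intro.Groups}) are the same for $A_X$ as for $B$. The remaining assertions follow from the choice of $B$.
\end{proof}
\end{thm}

\section{Recovering the measure class}\label{Recover}
The last ingredient in the proof of Theorem \ref{Intro.Main} is that the inclusion $N\subset M_X$ remembers both the group $\dual$ and the class of $\kappa_X$.

\begin{thm}\label{Recover.Main}
Let $\Theta:M_X\rightarrow M_{X'}$ be an isomorphism with $\Theta(N)=N$. Then there is a continuous automorphism of $\dual$ carrying the class of $\kappa_X$ to that of $\kappa_{X'}$.
\end{thm}

For $\gamma\in\Aut(N)$, let $\HS(\gamma)$ be the $N$-bimodule $L^2(N)$ with its left action twisted by $\gamma$. These bimodules are irreducible, and $\HS(\gamma)\cong\HS(\gamma')$ if and only if $\gamma$ and $\gamma'$ agree modulo inner automorphisms. Let $\widehat\theta$ be the dual action of $\dual$ on $N$, so that $\widehat\theta_\omega$ fixes $N_0$ pointwise and $\widehat\theta_\omega(u_\lambda)=\omega(\lambda)u_\lambda$. Since $N_0'\cap N=\mathbb C1$, the automorphism $\widehat\theta_\omega$ is outer for every $\omega\neq0$.

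\begin{lem}\label{Recover.Lem}
The central decomposition of the $N$-bimodule $L^2(M_X)$ is a direct integral over $(\dual,\kappa_X)$ whose fibre at $\omega$ is a non-zero multiple of $\HS(\widehat\theta_\omega)$.
\begin{proof}
Identify $L^2(M_X)$ with $L^2(\Omega)\otimes L^2(N)$ by sending $fx$ to $f\otimes x$. The right action of $N$ and the left action of $N_0$ are on the second factor, while $u_\lambda$ acts on the left as $U_\lambda\otimes u_\lambda$. The spectral decomposition of $U$ therefore gives a direct integral of the stated form, whose diagonal algebra is $U(\Lambda)''\otimes1$.

An operator commuting with the right action lies in $\mathbb B(L^2(\Omega))\vnotimes N$. If it also commutes with $N_0$, then it lies in $\mathbb B(L^2(\Omega))\otimes1$. The algebra of bimodule maps is thus $U(\Lambda)'\otimes1$, and its centre is the diagonal algebra.
\end{proof}
\end{lem}

\begin{proof}[Proof of Theorem \ref{Recover.Main}.]
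Let $\gamma$ be the restriction of $\Theta$ to $N$. The unitary $L^2(M_X)\rightarrow L^2(M_{X'})$ induced by $\Theta$ gives a second central decomposition of the $N$-bimodule $L^2(M_{X'})$. It is over $(\dual,\kappa_X)$, and its fibres are multiples of $\HS(\gamma\widehat\theta_\omega\gamma^{-1})$.

Central decompositions of representations of a separable C$^*$-algebra are unique, up to a measure class preserving isomorphism of the bases under which almost all fibres are equivalent \cite[Chapter 8]{Dixmier.Book}. Apply this to $C\otimes_{\max}C^{\mathrm{op}}$, where $C$ is a separable weakly dense C$^*$-subalgebra of $N$. The fibres are normal $N$-bimodules, so an equivalence between them for $C$ is also one for $N$. We obtain a measure class preserving isomorphism $\phi_0:(\dual,\kappa_X)\rightarrow(\dual,\kappa_{X'})$ such that, for $\kappa_X$-almost every $\omega$, the pair $(\omega,\phi_0(\omega))$ belongs to
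$$
\mathcal G=\big\{(\omega,\omega')\in\dual\times\dual:\gamma\widehat\theta_\omega\gamma^{-1}\widehat\theta_{\omega'}^{-1}\text{ is inner}\big\}.
$$

The set $\mathcal G$ is an analytic subgroup of $\dual\times\dual$. As the dual action is outer, $\mathcal G$ is the graph of an isomorphism $\phi$ between two subgroups of $\dual$. These subgroups are conull for $\kappa_X$ and $\kappa_{X'}$ respectively. Both measures dominate Haar measure, so both subgroups are equal to $\dual$. Thus $\phi$ is an automorphism of $\dual$ with analytic graph. It is therefore Borel, and hence continuous. Since it agrees with $\phi_0$ almost everywhere, it carries the class of $\kappa_X$ to that of $\kappa_{X'}$.
\end{proof}

We can now put the pieces together.
\begin{proof}[Proof of Theorem \ref{Intro.Main}.]
Theorem \ref{Masa.MainThm} shows that the masas $A_X\subset M_X$ have the properties in part 1.

Suppose that $X$ and $X'$ are isometric. By Proposition \ref{Measure.Main}, some permutation of $P$ carries the class of $\sigma_X$ to that of $\sigma_{X'}$. The corresponding automorphism of $\Lambda$ is then compatible with an isomorphism between the two Gaussian actions. It is also compatible with the automorphism of $R_0$ which permutes the tensor factors according to the induced permutation of $\dual_0$, and this automorphism preserves $D$. Together with the identity on $R$, these maps give an isomorphism $M_X\rightarrow M_{X'}$ carrying $A_X$ onto $A_{X'}$.

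Conversely, an isomorphism $M_X\rightarrow M_{X'}$ carrying $A_X$ onto $A_{X'}$ preserves the normalising towers, and so maps $N$ onto $N$. By Theorem \ref{Recover.Main} and Proposition \ref{Measure.Main}, $X$ and $X'$ are isometric.

It remains to identify the factors $M_X$ with $R$ in a Borel way. The orthogonal representation with spectral measure $\sigma_X$ is infinite dimensional, and the Gram--Schmidt process realises it on real $\ell^2$ as a Borel function of $X$. We may then take $\Omega$ to be the fixed Gaussian space over $\ell^2$, with each $U_\lambda$ a Borel function of $X$. The algebras $M_X$ and $A_X$ act on the fixed Hilbert space $\HS=L^2(\Omega)\otimes L^2(N)$, and have countable generating sets which are Borel in $X$. Hence they are Borel functions of $X$.

Each $M_X$ is in standard form, so all of them lie in the $\Unit{\HS}$-orbit of one standard copy of $R$. The stabiliser of $R$ is a closed subgroup of $\Unit{\HS}$, and the quotient map by a closed subgroup has a Borel section \cite[12.17]{Kechris.DST}. The bijection from the coset space onto the orbit is Borel, and so has a Borel inverse. There is therefore a Borel map $X\mapsto V_X\in\Unit{\HS}$ with $V_XM_XV_X^*=R$. The masas $V_XA_XV_X^*$ satisfy parts 1 and 2, and the final statement follows from the completeness of isometry on $\mathcal X$.
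\end{proof}

\section{Factors and the unitary group}\label{Other}
In this section we prove the other two theorems stated in the introduction. For the first, the normalising tower is replaced by two known rigidity results. Let $\Gamma$ be the direct product of two free groups of countably infinite rank.
\begin{enumerate}
\item For every free ergodic probability measure preserving action of $\Gamma$, the crossed product has a unique Cartan masa up to unitary conjugacy (Popa and Vaes \cite[Theorem 1.2 and Remark 1.3]{PV}). Hence isomorphic crossed products come from orbit equivalent actions.
\item Suppose that two free probability measure preserving actions of $\Gamma$ are orbit equivalent, and that each direct factor of $\Gamma$ is ergodic in both. Then the actions are conjugate with respect to an automorphism of $\Gamma$ (Monod and Shalom \cite[Theorem 1.6]{MS}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{Intro.Factors}.]
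Take both free groups to have basis $P\sqcup\{*\}$. Let $q:\Gamma\rightarrow\Lambda$ be the homomorphism sending each of the two bases to the standard generators of $\Lambda$. For $X\in\mathcal X$, let $\Gamma$ act on $[0,1]^\Gamma\times\Omega$ by the Bernoulli shift in the first coordinate, and through $q$ and the Gaussian action of section \ref{Masa} in the second. This action is free, and each direct factor of $\Gamma$ acts in a weakly mixing way. Let $Q_X$ be the crossed product, a \IIi factor. As in section \ref{Recover}, it is a Borel function of $X$ when represented in standard form on a fixed Hilbert space.

If $X$ and $X'$ are isometric, then the permutation of $P$ given by Proposition \ref{Measure.Main} induces an automorphism of $\Gamma$ with respect to which the actions are conjugate. Hence $Q_X\cong Q_{X'}$.

Suppose conversely that $Q_X\cong Q_{X'}$. By the two results above, the actions are conjugate with respect to some $\psi\in\Aut(\Gamma)$. The commutator subgroup of $\Gamma$ acts trivially on $\Omega$ and ergodically on $[0,1]^\Gamma$, so its fixed point algebra is $L^\infty(\Omega)$. The conjugacy therefore restricts to a conjugacy of the actions on $\Omega$. Both of these have kernel $\ker q$, as their spectral types dominate Haar measure on $\dual$. Thus $\psi$ induces an automorphism of $\Lambda$ with respect to which the two Gaussian actions are conjugate. The corresponding automorphism of $\dual$ carries the class of $\kappa_X$ to that of $\kappa_{X'}$, and $X$ and $X'$ are isometric by Proposition \ref{Measure.Main}.

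This reduces isometry on $\mathcal X$ to isomorphism of \IIi factors. The latter is Borel reducible to an orbit equivalence relation of $\Unit{\ell^2}$ by \cite{ST}, and so is complete.
\end{proof}

The final proof uses only section \ref{Code}. Isometry groups and permutation groups carry the topology of pointwise convergence.

\begin{proof}[Proof of Theorem \ref{Intro.Polish}.]
Let $G$ be a Polish group and let $X$ be its completion for a compatible left-invariant metric, so that $G$ is a closed subgroup of $\Iso(X)$. Fix a chain for $X$ as in Lemma \ref{Code.Chain}. Let $H$ be the group of pairs $(\varphi,s)\in\Iso(I)\times\Sym(J)$ such that $r\circ s=r$ and $\varphi$ carries $\overline L_j\cap(I\times I)$ onto $\overline L_{s(j)}\cap(I\times I)$ for every $j$. These sets are closed in $I\times I$, so $H$ is a closed subgroup, and hence is Polish.

By Lemma \ref{Code.Metric}, each $(\varphi,s)\in H$ preserves $Z$ and induces an isometry $g$ of $X$ with $\pi\circ\varphi=g\circ\pi$. The resulting homomorphism $H\rightarrow\Iso(X)$ is continuous, because $\pi$ is $1$-Lipschitz with dense range. It is also surjective. Indeed, given $g\in\Iso(X)$, relabelling the chain by $g\circ\pi$ gives a chain for the dense set $g(X_0)$ with the same code. Lemma \ref{Code.Unique} then provides an automorphism $\varphi$ of this code with $\pi\circ\varphi=g\circ\pi$. The preimage $H_G$ of $G$ is thus a Polish group which maps continuously onto $G$. By the open mapping theorem for Polish groups, $G$ is a topological quotient of $H_G$.

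Finally, the kernel
$$
e^{-w(y\sd z)}=\prod_{h\in W}e^{-w(h)|1_y(h)-1_z(h)|}
$$
on $I$ is a product of positive definite kernels. There are therefore unit vectors $(\xi_y)_{y\in I}$, with dense span in a separable Hilbert space $\HS$, such that $\langle\xi_y,\xi_z\rangle=e^{-w(y\sd z)}$. The group $\Iso(I)$ acts on $\HS$ by permuting these vectors. Since $\nm{\xi_y-\xi_z}^2=2-2e^{-w(y\sd z)}$, this action is a topological embedding into $\Unit{\HS}$. Letting $\Sym(J)$ act on $\ell^2(J)$, we obtain a topological embedding of $H_G$ into $\Unit{\HS\oplus\ell^2(J)}$. Its image is closed, as it is a Polish subgroup.
\end{proof}

\end{document}
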